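\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\OO}{\mathcal O}
\newcommand{\vac}{{\bf 1}}
\newcommand{\hV}{\widehat V}
\newcommand{\hR}{\widehat R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[]{Quasi-lisse Vertex Algebras and Symplectic Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conformal vertex superalgebra with finitely generated $C_2$-algebra is quasi-lisse if and only if the normalization of its associated variety has symplectic singularities in the sense of Beauville. The same is then true for the closure of every symplectic leaf. Thus the singularities which the Higgs branch conjecture predicts for vertex algebras of four-dimensional origin are, up to normalization, the only ones a quasi-lisse conformal vertex algebra can have. Moreover, we show that the quasi-lisse property can be tested in codimension two. The main step is to show that nilpotency of the conformal vector forces the surfaces transverse to leaves of codimension two to have Kleinian normalization. For positively graded algebras, it follows that all leaves have finite fundamental group and that two-dimensional associated varieties obey an ADE classification.
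\end{abstract}
\maketitle

\section{Introduction}

\subsection{Quasi-lisse vertex algebras}
Every vertex algebra $V$ has a Poisson quotient $R_V=V/C_2(V)$, introduced by Zhu \cite{Zh}. Its reduced spectrum $X_V$ is the associated variety of $V$ \cite{A12}. Following Arakawa and Kawasetsu \cite{AK}, one calls $V$ \emph{quasi-lisse} when $X_V$ is a finite union of symplectic leaves. This condition retains a good part of the theory of $C_2$-cofinite algebras. For vertex operator algebras it gives finitely many simple ordinary modules and modular differential equations for their characters \cite{AK}; see also \cite{AvEL}.

The basic examples are the admissible affine vertex algebras and their Drinfeld--Sokolov reductions \cite{A15}. All quasi-lisse simple affine vertex algebras at noncritical level were recently listed in \cite{ADS}, and families coming from gauge theory were constructed in \cite{AFM,ArDS}. Beyond such families, $X_V$ is hard to compute. A good illustration is given by the extensions $\mathcal C_p$ of $L_{-2+1/p}(\mathfrak{sl}_2)\otimes L_{-2-p}(\mathfrak{sl}_2)$ found by Adamovi\'c and Milas \cite{AdM}. They proved that $\mathcal C_p$ is quasi-lisse for $2\le p\le5$ by identifying it with a $\beta\gamma$-system, an affine vertex algebra or a $W$-algebra. They conjectured the same for larger $p$, where they expect no such identification. One would therefore like to know what can be said about $X_V$ without computing it.

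\subsection{Symplectic singularities and Higgs branches}
A normal variety $Z$ has \emph{symplectic singularities} \cite{Be} if its smooth locus carries a symplectic form whose pull-back to a resolution of $Z$ extends to a regular $2$-form. Such varieties are Gorenstein with rational singularities, and by a theorem of Kaledin \cite{Ka} they have finitely many symplectic leaves. The converse of Kaledin's theorem is false. For instance, the cone
\begin{equation}\label{fermat}
x^d+y^d+z^d=0,\qquad \{x,y\}=z^{d-1},\quad \{y,z\}=x^{d-1},\quad \{z,x\}=y^{d-1},
\end{equation}
has two leaves, but its singularity is not rational for $d\ge3$.

Beem and Rastelli \cite{BR} conjectured that the associated variety of the vertex algebra of a 4d $N=2$ SCFT is the Higgs branch of the theory, and Higgs branches are expected to have symplectic singularities; see the discussion in \cite{AFM}. The definition of a quasi-lisse algebra keeps only the weaker property of having finitely many leaves. The stronger property has been seen, up to normalization, in examples where $X_V$ is known explicitly: nilpotent orbit closures \cite{Pa,Be}, their Slodowy slices, and hypertoric varieties \cite{AFM}. We are not aware of a result in the literature that restricts the singularities of $X_V$ for a general quasi-lisse $V$.

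\subsection{This paper and its main results}
We show that, in the presence of a conformal vector, the two properties are equivalent. For a Poisson variety $Y$, let $Y_{\le j}$ be the closed set of points where the Poisson bracket has rank at most $j$.

\begin{theorem}\label{main}
Let $V$ be a conformal vertex superalgebra such that $R_V$ is finitely generated. The following conditions are equivalent.
\begin{itemize}
\item[(1)] $V$ is quasi-lisse.
\item[(2)] Every irreducible component $Y$ of $X_V$ has even dimension, say $2r$, and
$$\operatorname{codim}_Y Y_{\le 2r-2}\ge2,\qquad \operatorname{codim}_Y Y_{\le 2r-4}\ge3.$$
\item[(3)] The normalization of every irreducible component of $X_V$ has symplectic singularities, with symplectic form inverse to the Poisson bracket.
\end{itemize}
If they hold, then the normalization of the closure of every symplectic leaf of $X_V$ has symplectic singularities.
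\end{theorem}

We do not assume that $V$ is simple or self-dual, that $R_V$ is reduced, or that $L(0)$ is bounded below. The vertex algebra enters the proof through the following local statement. By a \emph{Kleinian} ring we mean $\C[[x_1,x_2]]^\Gamma$, where $\Gamma\subset SL_2(\C)$ is a finite, possibly trivial, subgroup.

\begin{theorem}\label{local}
Let $V$ be as above, and assume that the conformal vector is nilpotent in $R_V$. Let $Y$ be an irreducible component of $X_V$ of dimension $2r$ with $\dim Y_{\le2r-2}\le 2r-2$, and let $y\in Y$ be a point of rank $2r-2$. Then, at each point over $y$, the completed local ring of the normalization of $Y$ is a power series ring in $2r-2$ variables over a Kleinian ring.
\end{theorem}

Here is the idea. We modify $L(0)$ by a zero mode so that it grades a completion of $V$ at $y$. If a transverse surface is not Kleinian, then all functions on it have non-positive weight. We deduce that, along this surface, a vector of weight $d$ involves at least $d/2-C$ derivatives, for a fixed constant $C$. The weight $2N$ part of $L(-2)^N\vac$ involves at most $N$ derivatives. On the other hand, for any $n$ and large $N$, nilpotency expresses $L(-2)^N\vac$ as a sum of products $a_{(-n)}b$. This forces at least $N+(n-1)/2-2C$ derivatives, a contradiction.

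Now let $V$ be quasi-lisse and positively graded with $V_0=\C\vac$. Let $S$ be a leaf of $X_V$, and $Z$ the normalization of its closure. Theorem \ref{main} has the following consequences (cf.\ Corollary \ref{conical}).
\begin{itemize}
\item $Z$ is Gorenstein with rational singularities, and its Hilbert series is palindromic.
\item The fundamental group of $S$ is finite.
\item If $\dim S=2$, then $Z\cong\C^2/\Gamma$ with $\Gamma\subset SL_2(\C)$ finite.
\item Only countably many varieties $Z$ occur.
\end{itemize}

Sections \ref{sec-filt} and \ref{sec-slice} set up the completion and its grading. Theorem \ref{local} is proved in Section \ref{sec-klein}, using an estimate whose proof is postponed to Section \ref{sec-est}. Theorem \ref{main} is proved in Section \ref{sec-global}.

\subsection{Notation} We work over $\C$ and use the following conventions.
\begin{itemize}
\item $V$ is a vertex superalgebra with vacuum $\vac$ and fields $Y(a,z)=\sum a_{(n)}z^{-n-1}$. Ideals are $\Z_2$-graded and commutators are supercommutators.
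\item $\omega$ is the conformal vector, $L(n)=\omega_{(n+1)}$, and $\partial=L(-1)$.
\item $C_n(V)$ is the span of all $a_{(-n)}b$. We write $R=R_V=V/C_2(V)$, and $\bar a$ for the class of $a$. The product and the Poisson bracket on $R$ are induced by $a_{(-1)}b$ and $a_{(0)}b$. We always assume that $R$ is finitely generated.
\item $X_V$ is the spectrum of $R$ modulo its nilradical, which contains the odd part. It inherits a Poisson bracket from the even part of $R$. It has finitely many leaves if and only if $\dim (X_V)_{\le 2s}\le 2s$ for all $s$.
\item $E$ is the derivation of $R$ induced by $L(0)$. It satisfies
\begin{equation}\label{liouville}
E\{a,b\}=\{Ea,b\}+\{a,Eb\}-\{a,b\}.
\end{equation}
\item $\xi_g=\{g,\cdot\}$ is the Hamiltonian derivation of $g$.
\item We freely use the fact that, in characteristic zero, an even derivation preserving an ideal also preserves its radical and its minimal primes (cf.\ \cite{Se}).
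\end{itemize}

\section{Filtrations and completions}\label{sec-filt}

We shall use the standard identities below. The signs $\pm$ will play no role.
\begin{align}
[a_{(m)},b_{(n)}]&=\sum_{j\ge0}\binom mj(a_{(j)}b)_{(m+n-j)},\label{comm}\\
(a_{(m)}b)_{(n)}&=\sum_{j\ge0}(-1)^j\binom mj\left(a_{(m-j)}b_{(n+j)}\pm b_{(m+n-j)}a_{(j)}\right),\label{assoc}\\
a_{(n)}b&=\sum_{j\ge0}\pm\frac1{j!}\,\partial^j(b_{(n+j)}a).\label{skew}
\end{align}
The next lemma is a consequence of results of Li \cite{Li}. We include the short argument.

\begin{lemma}\label{Cn}
Assume that $\bar\omega$ is nilpotent. Then for each $n\ge2$ there is $N\ge1$ such that $L(-2)^NV\subset C_n(V)$.
\end{lemma}
\begin{proof}
The spaces $C_n=C_n(V)$ decrease with $n$, and by \eqref{comm} they are preserved by all negative modes. Expand the vector $(a_{(-1)}b)_{(-2n+1)}v\in C_{n+1}$ using \eqref{assoc}. All terms other than $a_{(-n)}b_{(-n)}v$ lie in $C_{n+1}$. Hence $a_{(-n)}C_n\subset C_{n+1}$.

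The assertion holds for $n=2$. Suppose that $L(-2)^NV\subset C_n$. By \eqref{comm},
$$L(-2)^Na_{(-n)}b\equiv a_{(-n)}L(-2)^Nb\equiv0 \pmod{C_{n+1}},$$
so $L(-2)^{2N}V\subset C_{n+1}$.
\end{proof}

\subsection{The filtration attached to an ideal}
Let $\mathfrak a\subset R$ be an ideal. Define the \emph{order} of the mode $a_{(n)}$ to be $-4(n+1)+1$ if $\bar a\in\mathfrak a$, and $-4(n+1)$ otherwise. For $p\in\Z$, let $\Phi^p=\Phi^p_{\mathfrak a}$ be the span of the monomials
$$a^1_{(n_1)}\cdots a^k_{(n_k)}\vac\qquad(a^i\in V,\ n_i\in\Z)$$
in which the orders add up to at least $p$. For $\mathfrak a=0$ this is essentially Li's canonical filtration \cite{Li}, scaled so that a derivative has order $4$.

\begin{lemma}\label{filt}
\begin{itemize}
\item[(a)] We have $\Phi^p=V$ for $p\le0$ and $C_2(V)\subset\Phi^4$. For $p\ge 0$ the image of $\Phi^p$ in $R$ is $\mathfrak a^p$.
\item[(b)] We have $(\Phi^p)_{(n)}\Phi^q\subset\Phi^{p+q-4(n+1)}$ and $\partial\Phi^p\subset\Phi^{p+4}$.
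\item[(c)] If $f$ is even and $\{\bar f,\mathfrak a\}\subset\mathfrak a$, then $f_{(i)}\Phi^p\subset\Phi^{p-4i}$ for $i\ge0$.
\item[(d)] $G=\bigoplus_p\Phi^p/\Phi^{p+1}$ is a supercommutative algebra, on which $a_{(-1)}$ induces multiplication by the class of $a$ and $\partial$ induces a derivation of degree $4$. As a differential algebra it is generated by $G^0=R/\mathfrak a$ and $G^1=\mathfrak a/\mathfrak a^2$. Each $G^p$ is a finitely generated $G^0$-module.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{comm}, the commutator of modes of orders $s$ and $t$ is a sum of modes of order at least $s+t+2$. By induction on the length, $\Phi^p$ is therefore spanned by those of the above monomials in which all $n_i$ are negative. This gives (a).

The first part of (b) follows from \eqref{assoc} by induction on the length of a monomial in $\Phi^p$. The second follows from $[\partial,a_{(n)}]=-na_{(n-1)}$. For (c), note that $f_{(i)}\vac=0$, and that commuting $f_{(i)}$ with a mode lowers its order by at most $4i$.

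The operators induced on $G$ by the modes supercommute, and $\vac$ is a cyclic vector for them. So $G$ is identified with the algebra they generate. Non-negative modes induce zero, and $a_{(-j-1)}$ induces $\partial^j\bar a/j!$, where $\bar a$ is taken in $G^0$ or in $G^1$. By the Leibniz rule, $G^p$ is generated over $G^0$ by the monomials of degree $p$ in the derivatives of a finite set of generators of $R$ and of $\mathfrak a$. This proves (d).
\end{proof}

\subsection{Completion at a point}
Let $\m\subset R$ be the maximal ideal of a point $y\in X_V$, and let $\hR$ be the $\m$-adic completion of $R$. By Lemma \ref{filt}(d), the spaces $V/\Phi^p_\m$ are finite-dimensional. Set
$$\hV=\varprojlim V/\Phi_\m^p.$$
This is a linearly compact vector space. It surjects onto $\hR$, and the kernel is the closure of $C_2(V)$. We again denote this map by $a\mapsto\bar a$.

By Lemma \ref{filt}(b), the products $a_{(n)}b$ extend to jointly continuous products on $\hV$. The space $\hV$ need not be a vertex superalgebra. However, $a_{(-j-1)}\hV$ lies in the closure of $\Phi_\m^{4j}$ for every $a$, and so does $\partial^j\hV$. Hence the sums in \eqref{comm}--\eqref{skew} converge uniformly, and these identities hold in $\hV$.

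For an ideal $\mathfrak a\subset\hR$, define $\Phi^p_{\mathfrak a}\subset\hV$ as before, but using closed spans. For the maximal ideal this gives the closures of the spaces $\Phi^p_\m$.

\begin{lemma}\label{filt-hat}
Lemma \ref{filt} holds for $\hV$ and any ideal $\mathfrak a\subset\hR$.
\end{lemma}
\begin{proof}
The same proof applies, with finite sums replaced by convergent ones. In (d), the vector $\vac$ is at first only known to generate a dense subspace of each $G^p$. But the $G^0$-span of the finitely many monomials at the end of that proof is closed, being a continuous image of a linearly compact space. It is dense by the Leibniz rule and continuity. So it equals $G^p$.
\end{proof}

\section{Construction of the slice grading}\label{sec-slice}

Until the end of Section \ref{sec-est} we keep the assumptions of Theorem \ref{local}, and we complete at $y$.

\subsection{The transverse surface}
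We first recall the formal Darboux--Weinstein theorem \cite{We,Ka}. We give the proof because $\hR$ may have nilpotent and odd elements.

\begin{lemma}\label{darboux}
There are even elements $u_1,\dots,u_{2r-2}$ of the maximal ideal of $\hR$ such that the matrix $(\{u_i,u_j\})$ is constant and invertible, and
$$\hR=P[[u_1,\dots,u_{2r-2}]],$$
where $P$ is the Poisson centralizer of the $u_i$. Moreover, there is an even element $\bar h$ of the ideal $(u_1,\dots,u_{2r-2})$ such that $\widetilde E=E-\xi_{\bar h}$ satisfies
$$\widetilde Eu_i=\tfrac12u_i,\qquad \widetilde EP\subset P.$$
\end{lemma}
\begin{proof}
Suppose that $s,t$ are even elements of the maximal ideal and $\{s,t\}$ is a unit. After dividing $t$ by this unit we have $\{s,t\}=1+ct^k$ with $k=1$. Replacing $t$ by $t-ct^{k+1}/(k+1)$ increases $k$, so in the limit $\{s,t\}=1$. Taylor's formula for the commuting derivations $\xi_s,\xi_t$ now gives $\hR=P_1[[s,t]]$, where $P_1$ is their common kernel. We repeat this inside $P_1$. Since the rank at $y$ is $2r-2$, the process stops after $r-1$ steps.

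By \eqref{liouville}, the elements $g_i=Eu_i-\frac12u_i$ satisfy $\{g_i,u_j\}+\{u_i,g_j\}=0$. The formal Poincar\'e lemma gives $\bar h$ with $g_i=\{\bar h,u_i\}$. The derivation $\widetilde E$ also satisfies \eqref{liouville}. Applying it to $\{u_i,a\}=0$ shows that it preserves $P$.
\end{proof}

Each formal branch of $Y$ at $y$ has the form $\Spec B[[u_1,\dots,u_{2r-2}]]$, where $B=P/\p$ for a minimal prime $\p$ of $P$, and $\dim B=2$. Fix such a branch and let $\widetilde B$ be the normalization of $B$. Normalization commutes with completion, so Theorem \ref{local} is the assertion that $\widetilde B$ is Kleinian.

The even part of $P$ induces a Poisson bracket on $B$, and $\widetilde E$ acts on $B$. Let $\m_B$ be the maximal ideal of $B$ and $U=\Spec B\setminus\{\m_B\}$. Let $\Omega_B$ be the module of continuous differentials of $B$, and $\Omega$ its restriction to $U$.

\begin{lemma}\label{surface}
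\begin{itemize}
\item[(a)] The ideal generated by $\{B,B\}$ has radical $\m_B$. In particular, $\widetilde E$ preserves the maximal ideals of $B$ and $\hR$.
\item[(b)] A coherent sheaf on $U$ to which all the derivations $\xi_g$, $g\in B$, lift is locally free.
\item[(c)] $U$ is regular, $\Gamma(U,\OO_U)=\widetilde B$, and the bracket is inverse to a nowhere vanishing section $\sigma$ of $\Lambda^2\Omega$.
\end{itemize}
\end{lemma}
\begin{proof}
On our branch, the ideal in (a) cuts out the locus of rank $2r-2$. This locus contains $y$ and has dimension at most $2r-2$, which gives the first assertion. The ideal is $\widetilde E$-stable by \eqref{liouville}, which gives the second.

A Poisson bracket on a one-dimensional complete local domain with residue field $\C$ is zero, since its derivations form a module of rank one. By (a), $B$ therefore has no Poisson prime of height one. The Fitting ideals of a sheaf as in (b) are stable under all $\xi_g$, so each of them is either $0$ or $\OO_U$. This proves (b).

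In particular, $\Omega$ is locally free of rank two, and $U$ is regular by the Jacobian criterion. The rest of (c) follows from (a) and the fact that $\m_B$ has height two.
\end{proof}

\subsection{The modified conformal weight}
Choose an even lift $h\in\hV$ of $\bar h$, and set $\widetilde L=L(0)-h_{(0)}$. This operator induces $\widetilde E$ on $\hR$, kills $\vac$, and satisfies
\begin{equation}\label{grading}
[\widetilde L,a_{(n)}]=(\widetilde La)_{(n)}-(n+1)a_{(n)}.
\end{equation}
By Lemma \ref{surface}(a), it preserves the filtration attached to the maximal ideal. So it acts on the finite-dimensional spaces $V/\Phi^p_\m$.

Choose a $\Q$-linear map $\rho:\C\to\Q$ with $\rho(1)=1$. Let $D$ act on the generalized $\lambda$-eigenspace of $\widetilde L$ in $V/\Phi_\m^p$ by the scalar $\rho(\lambda)$. In the limit we get an operator $D$ on $\hV$ which again satisfies \eqref{grading}.

From now on \emph{weight} means eigenvalue of $D$, and $\hV(d)$ denotes the space of vectors of weight $d$. Every vector is a convergent sum of homogeneous components, and every closed $\widetilde L$-stable subspace contains the components of its elements. We have
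\begin{equation}\label{weights}
\hV(d)_{(n)}\hV(e)\subset\hV(d+e-n-1).
\end{equation}
The operator $D$ induces derivations of $\hR$, $P$ and $B$ satisfying \eqref{liouville}. Thus
$$Du_i=\tfrac12u_i,\qquad D\sigma=\sigma.$$

It also acts on $\widetilde B=\Gamma(U,\OO_U)$. The conductor is $D$-stable, and multiplication by a nonzero homogeneous element of it identifies $\widetilde B$ with a $D$-stable ideal of $B$. So elements of $\widetilde B$ also decompose into homogeneous components. In particular, the maximal ideal of $\widetilde B$ is generated by nonzero homogeneous elements $z_1,\dots,z_k$.

The next lemma belongs to the classical theory of surfaces with $\C^*$-action.

\begin{lemma}\label{dichotomy}
Either $\widetilde B$ is Kleinian, or all $z_i$ have negative weight.
\end{lemma}
\begin{proof}
The canonical module of $\widetilde B$ is freely generated by $\sigma$, so $\widetilde B$ is Gorenstein. Hence it is Kleinian as soon as it has a rational singularity. Let $B'=\bigoplus_dB'_d$ be the span of the homogeneous elements of $\widetilde B$. Then $B'_0$ is a complete normal local ring, $B'=B'_0[z_1,\dots,z_k]$, each $B'_d$ is finite over $B'_0$, and $\widetilde B$ is the completion of $B'$.

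Suppose that all $z_i$ have positive weight. Then $B'$ is a positively graded normal ring of dimension two. By the criterion of Flenner \cite{Fl81} and Watanabe \cite{Wa}, such a ring has a rational singularity if and only if its canonical module lies in positive degrees. This holds because $\sigma$ has weight $1$.

Suppose next that the weights of the $z_i$ are neither all positive nor all negative. Then $B'_0\ne\C$. Since $D\neq0$, the ring $B'$ is transcendental over $B'_0$. By the dimension formula, $B'_0=\C[[t]]$ and the transcendence degree is one. A ratio of two elements of the same weight is therefore algebraic over $\C((t))$, and by normality it lies in $\C((t))$. Hence $B'$ is a subring of $\C((t))[s^{\pm1}]$ whose nonzero graded pieces have the form $t^is^j\C[[t]]$. So $\widetilde B$ is the completion of a normal toric surface, and its singularity is rational.
\end{proof}

\begin{remark}
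The second possibility cannot be excluded by looking only at the Poisson algebra $B$ and the derivation $D$. For $d\ge4$ it is realized by the cone \eqref{fermat}, with $x,y,z$ of weight $-1/(d-3)$.
\end{remark}

\section{Kleinian singularities in codimension two}\label{sec-klein}

In this section and the next we assume that all $z_i$ have negative weight, and we derive a contradiction.

Choose $K\ge1$ such that $\p^K$ vanishes in the localization $P_\p$. Set
$$\q=(u_1,\dots,u_{2r-2})+\p^K\hR,\qquad A=\hR/\q=P/\p^K,\qquad \n=\p/\p^K.$$
Thus $\n$ is nilpotent and $A/\n=B$. Let $\pi:\hV\to B$ be the projection.

We write $\Phi=\Phi_\q$ for the filtration of $\hV$ attached to $\q$, and $G$ for its associated graded algebra. The filtration is stable under $\widetilde L$, and hence under $D$. Each $G^p$ is a finitely generated $A$-module, so it defines a sheaf on the topological space $\Spec B$.

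\begin{proposition}\label{estimate}
\begin{itemize}
\item[(a)] A section of $G^p$ over an open subset of $U$ which vanishes at the generic point is zero.
\item[(b)] There is a constant $C$, independent of $p$, such that every nonzero section in $\Gamma(U,G^p)$ of weight $d\in\Q$ satisfies $d\le p/2+C$.
\end{itemize}
\end{proposition}

The proof is given in Section \ref{sec-est}.

\subsection{The saturated filtration}
Proposition \ref{estimate} says nothing about elements of $G$ supported at the closed point. We remove them by an elementary form of microlocalization; for the sheaf version of this idea see \cite{AKM}.

Fix an even homogeneous vector $f\in\hV$ of weight $d_0<0$ with $\bar f\in P$ and $\pi(f)\ne0$. Then $\{\bar f,\q\}\subset\q$, so Lemma \ref{filt}(c) applies to $f$. Put $\phi=f_{(-1)}$ and
$$I^p=\{v\in\hV\mid \phi^kv\in\Phi^p\text{ for some }k\ge0\}.$$
Since $B$ is a domain, we have $\pi(I^1)=0$. If $\bar f^{\,k}$ kills the $\bar f$-power torsion of $G^0,\dots,G^{p-1}$, then $I^p$ is the preimage of $\Phi^p$ under $\phi^{kp}$. Hence $I^p$ is closed.

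\begin{lemma}\label{mult}
For $i\ge0$ and $n\in\Z$ we have
$$f_{(i)}I^q\subset I^{q-4i},\qquad (I^p)_{(n)}I^q\subset I^{p+q-4(n+1)}.$$
\end{lemma}
\begin{proof}
For a mode $T=a_{(n)}$, put $T_j=(\ad\phi)^jT$. We have
\begin{equation}\label{ore}
[\phi,a_{(n)}]=\sum_{i\ge0}(-1)^i(f_{(i)}a)_{(n-1-i)},\qquad
\phi^kT=\sum_{j=0}^k\binom kjT_j\phi^{k-j}.
\end{equation}
So $T_j$ is a convergent sum of modes $b_{(m)}$ with $m\le n-j$, and $T_j\hV\subset\Phi^{4(j-n-1)}$. We claim:
\begin{equation}\label{principle}
\text{if } T_j\Phi^q\subset I^{q'}\text{ for all }j\ge0,\text{ then }TI^q\subset I^{q'}.
\end{equation}
Indeed, let $v\in I^q$ and take $k$ large. For each $j\le k$, either $\phi^{k-j}v\in\Phi^q$ or $T_j\hV\subset\Phi^{q'}$. Hence $\phi^kTv\in I^{q'}$, and so $Tv\in I^{q'}$. We apply \eqref{principle} four times.

First take $T=f_{(i)}$. Then $T\Phi^q\subset\Phi^{q-4i}$, and for $j\ge1$ the modes occurring in $T_j$ have order at least $-4i$. This gives the first assertion.

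Next take $T=\partial=\omega_{(0)}$. Then $T_1=-f_{(-2)}$, and we get $\partial I^q\subset I^{q+4}$.

Now let $T=a_{(n)}$ with $a\in\Phi^p$. By \eqref{ore} and Lemma \ref{filt}(c), each $T_j$ is a sum of modes $b_{(m)}$ with $b\in\Phi^{p'}$ and $p'-4m\ge p-4n$. Hence
$$(\Phi^p)_{(n)}I^q\subset I^{p+q-4(n+1)}.$$
By \eqref{skew} and the previous step, it follows that
$$(I^p)_{(n)}\Phi^q\subset I^{p+q-4(n+1)}.$$

Finally, let $T=a_{(n)}$ with $a\in I^p$. By \eqref{ore} and the first assertion, each $T_j$ is a sum of modes $b_{(m)}$ with $b\in I^{p'}$ and $p'-4m\ge p-4n$. The last inclusion shows that \eqref{principle} applies with $q'=p+q-4(n+1)$.
\end{proof}

\begin{lemma}\label{bound}
If $v\in\hV(d)$ lies in $I^p$ but not in $I^{p+1}$, then $p\ge2d-2C$.
\end{lemma}
\begin{proof}
For $w\in I^p$ define
$$s(w)=\bar f^{-k}\,[\phi^kw]\in G^p[\bar f^{-1}],\qquad k\gg0.$$
The kernel of $s$ is $I^{p+1}$, so $s(v)$ is nonzero, and it has weight $d$. By Proposition \ref{estimate}, it suffices to show that $s(v)$ extends to a section over $U$.

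Let $g\in\hV$ be even with $\pi(g)\in\m_B$, and put $\psi=g_{(-1)}$. For $j\ge1$, the operator $(\ad\phi)^j\psi$ raises the filtration $\Phi$ by at least $4j$. So \eqref{ore} shows that $\psi$ preserves $I^p$ and $s(\psi w)=\bar g\,s(w)$.

Suppose that $w\in I^p\cap\Phi^{p'}$ with $p'<p$. Its class in $G^{p'}$ is killed by a power of $\bar f$. By Proposition \ref{estimate}(a), this class vanishes on $U$, so it is killed by a power of $\bar g$. Thus $\psi^kw\in I^p\cap\Phi^{p'+1}$ for some $k$.

Iterating, we find $k$ with $\psi^kv\in\Phi^p$. Then $\bar g^{\,k}s(v)$ comes from $G^p$, so $s(v)$ extends to the open set $\{\pi(g)\ne0\}$. These sets cover $U$, and the extensions glue by Proposition \ref{estimate}(a).
\end{proof}

\subsection{Powers of the conformal vector}

\begin{lemma}\label{power}
For every $N\ge1$,
$$\pi\big(f_{(1)}^NL(-2)^N\vac\big)=N!\,\big(\widetilde E\pi(f)\big)^N.$$
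This is a nonzero element of $B$ of weight $Nd_0$.
\end{lemma}
\begin{proof}
Put $T=f_{(1)}$, and let $\delta(X)=[X,L(-2)]$ for an operator $X$. Since $\bar\omega$ is nilpotent, $\pi\circ L(-2)=0$. Therefore
\begin{align*}
\pi\big(T^NL(-2)^N\vac\big)&=\pi\big(\delta^N(T^N)\vac\big)\\
&=\sum_{k_1+\dots+k_N=N}\frac{N!}{k_1!\cdots k_N!}\,\pi\big(\delta^{k_1}(T)\cdots\delta^{k_N}(T)\vac\big).
\end{align*}
By \eqref{comm},
$$\delta(b_{(m)})=(m-1)b_{(m-2)}+(L(0)b)_{(m-2)}-(L(1)b)_{(m-3)}+\cdots.$$
So for $k\ge1$ the operator $\delta^k(T)$ is a sum of modes $b_{(m)}$ with $m\le1-2k$. These have order at least $8(k-1)$. The operator $T$ itself lowers the filtration by at most $4$.

Since $\sum(k_i-1)=0$, a product in which some $k_i\ge2$ sends $\vac$ into $\Phi^4\subset\ker\pi$. Only the term with all $k_i=1$ remains, and it equals $N!\,\pi(L(0)f)^N$.

As $\bar f\in P$ and $\bar h\in(u_1,\dots,u_{2r-2})$, we have $\pi(h_{(0)}f)=0$. Thus $\pi(L(0)f)=\widetilde E\pi(f)$. This element has weight $d_0$. It is nonzero, because an element killed by $\widetilde E$ has weight zero.
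\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{dichotomy}, it suffices to contradict the assumption made at the start of this section. Choose $n\ge2$ with $n-1>2C$. By Lemma \ref{Cn} there is $N$ such that
$$L(-2)^N\vac=\sum_i a^i_{(-n)}b^i$$
for finitely many $a^i,b^i\in V$.

Let $v\in\hV$ be the component of weight $2N$ of this vector. By \eqref{weights}, $v$ is a convergent sum of vectors $a_{(-n)}b$ with $a\in\hV(d)$, $b\in\hV(e)$ and $d+e+n-1=2N$. By Lemmas \ref{bound} and \ref{mult}, each of these lies in $I^p$ for an integer
$$p\ge(2d-2C)+(2e-2C)+4(n-1)=4N+2(n-1)-4C>4N.$$
Since $I^{4N+1}$ is closed, it contains $v$. By Lemma \ref{mult}, $f_{(1)}^Nv\in I^1$, and so $\pi(f_{(1)}^Nv)=0$.

On the other hand, $f_{(1)}$ changes weights by $d_0-2$. So $\pi(f_{(1)}^Nv)$ is the component of weight $Nd_0$ of $\pi(f_{(1)}^NL(-2)^N\vac)$. This is nonzero by Lemma \ref{power}, a contradiction.
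\end{proof}

\section{Proof of the weight estimate}\label{sec-est}

Here we prove Proposition \ref{estimate}. The difficulty is that $G$ is only known as a quotient of an algebra of jets, and a quotient of a vector bundle can have sections of much larger weight than the bundle itself. We control the quotients by using the Hamiltonian symmetry.

Let $\mathfrak L$ be the span of $D$ and the operators $a_{(0)}$, where $a\in\hV$ is even and $\bar a\in P$. This is a Lie algebra. It preserves $\Phi$ and acts on $G$ by derivations. The operators $a_{(0)}$ commute with $\partial$ and kill the elements $u_i\in G^1$, while $[D,\partial]=\partial$.

Let $\mathcal T$ be the category of coherent sheaves on $U$ with an action of $\mathfrak L$ satisfying the Leibniz rule. By Lemma \ref{surface}(b), all its objects are locally free. The quotients $\n^jG^p/\n^{j+1}G^p$ restrict to objects of $\mathcal T$. This already proves Proposition \ref{estimate}(a).

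For a sheaf $\mathcal F$ on $U$ with an action of $D$, let $\mu(\mathcal F)$ be the supremum of the rational eigenvalues of $D$ on $\Gamma(U,\mathcal F)$. If $\mathcal F'\subset\mathcal F$ is $D$-stable, then
\begin{equation}\label{mu}
\mu(\mathcal F')\le\mu(\mathcal F)\le\max\{\mu(\mathcal F'),\mu(\mathcal F/\mathcal F')\}.
\end{equation}
Let $\mathcal E\in\mathcal T$ be the restriction of $\n/\n^2$, with its parity forgotten.

\begin{lemma}\label{tensor}
There is an integer $c\ge1$ such that, for all $k,l\ge0$, every subquotient $\mathcal F$ of $\Omega^{\otimes k}\otimes\mathcal E^{\otimes l}$ in $\mathcal T$ satisfies $\mu(\mathcal F)\le k+cl$.
\end{lemma}
\begin{proof}
The category $\mathcal T$ is a rigid abelian tensor category, the stalk at the generic point is a fibre functor, and the endomorphisms of $\OO_U$ are the constants. So $\mathcal T$ is Tannakian over $\C$. As $\C$ is algebraically closed, the tensor subcategory generated by one object is the category of representations of a complex algebraic group \cite[6.20]{De}. By Chevalley's theorem, tensor products of semisimple objects of $\mathcal T$ are therefore semisimple.

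The object $\Omega$ is simple. Indeed, for $g\in B$ the operator $\xi_{g^2}-2g\xi_g$, formed from Lie derivatives, sends a $1$-form $\alpha$ to $2\alpha(\xi_g)\,dg$. At the generic point, a subobject containing $\alpha\ne0$ thus contains $dg$ for all $g$ outside a proper subspace of $B$, and hence for all $g$.

Let $\mathcal E^{ss}$ be the direct sum of the composition factors of $\mathcal E$. By the above, every composition factor of $\mathcal F$ is a direct summand of $\Omega^{\otimes k}\otimes(\mathcal E^{ss})^{\otimes l}$. By \eqref{mu} it suffices to bound $\mu$ for this last sheaf. For this we use only the action of $D$.

Let $\OO\langle t\rangle$ be the free $\OO_U$-module on a generator of weight $t$. All weights of $\widetilde B$ are non-positive, so $\mu(\OO\langle t\rangle)=t$. The vector field $D$ has no zeros on $U$, because $Dz_i$ is a nonzero multiple of $z_i$ for each $i$. The form $\iota_D\sigma$ has weight $1$ and generates the kernel of contraction with $D$. So there is an exact sequence
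$$0\longrightarrow\OO\langle1\rangle\longrightarrow\Omega\stackrel{\iota_D}{\longrightarrow}\OO\langle0\rangle\longrightarrow0.$$

The sheaf $\mathcal E^{ss}$ is the restriction of a direct sum $M$ of $D$-stable subquotients of $\n/\n^2$. The module $M$ has finitely many homogeneous generators. So $\operatorname{Hom}_B(M,B)$ is a $D$-stable submodule of a free module with a homogeneous basis, and it too has finitely many homogeneous generators. Since $\mathcal E^{ss}$ is locally free, they define an embedding $\mathcal E^{ss}\hookrightarrow\bigoplus_i\OO\langle t_i\rangle$.

Choose an integer $c\ge1$ with $c\ge t_i$ for all $i$. Then $\Omega^{\otimes k}\otimes(\mathcal E^{ss})^{\otimes l}$ embeds in an iterated extension of sheaves $\OO\langle t\rangle$ with $t\le k+cl$. The lemma follows from \eqref{mu}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}(b)]
By the choice of $K$ and part (a), the image of $\p^K$ in $G^1$ vanishes on $U$. The derivation $\partial$ extends to localizations, so the differential ideal generated by this image also vanishes on $U$. It is $\mathfrak L$-stable, and we replace $G$ by the quotient. Then $G$ is generated, as a differential algebra, by $A$ and the $u_i$.

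Let $\mathcal N\subset G$ be the ideal generated by all $\partial^je$ with $e\in\n$, $j\ge0$. Let $\mathcal J$ be the ideal generated by all $\partial^ia$ with $a\in A$, $i\ge1$. Both are $\mathfrak L$-stable. The $B$-module
$$G_{k,l}=(\mathcal J^k\mathcal N^l+\mathcal N^{l+1})/(\mathcal J^{k+1}\mathcal N^l+\mathcal N^{l+1})$$
is generated by the products
\begin{equation}\label{product}
(\partial^{i_1}a_1)\cdots(\partial^{i_k}a_k)\,(\partial^{j_1}e_1)\cdots(\partial^{j_l}e_l)\,w,
\end{equation}
where $a_\nu\in A$, $i_\nu\ge1$, $e_\nu\in\n$, $j_\nu\ge0$, and $w$ is a monomial in the $u_\nu$ and their derivatives.

Put $i=\sum i_\nu$ and $j=\sum j_\nu$. Let $p_w$ and $d_w$ be the degree and the weight of $w$. The element $\partial^mu_\nu$ has degree $4m+1$ and weight $m+\frac12$. So if \eqref{product} has degree $p$, then
\begin{equation}\label{count1}
p=4i+4j+p_w,\qquad k\le i,\qquad d_w\le p_w/2.
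\end{equation}

Next we bound $l$. Derivatives of nilpotent elements are nilpotent. So the ideal generated by the $\partial^me$ with $e\in\n$ and $m<c$ is generated by finitely many nilpotent elements. Let its $l_0$-th power be zero. At most $j/c$ of the numbers $j_\nu$ are greater than or equal to $c$. Hence \eqref{product} vanishes unless
\begin{equation}\label{count2}
cl\le j+cl_0.
\end{equation}
In particular, $G^p$ has a finite $\mathfrak L$-stable filtration whose quotients are the degree $p$ parts $G^p_{k,l}$.

Fix the numbers $i_\nu,j_\nu$ and the monomial $w$. As an element of $G_{k,l}^p$, the product \eqref{product} depends only on the classes of $a_\nu$ in $B$ and of $e_\nu$ in $\n/\n^2$. It is a derivation in each $a_\nu$ and is $B$-linear in each $e_\nu$. Since $G_{k,l}^p$ is finitely generated, we get a $B$-linear map
$$\Omega_B^{\otimes k}\otimes(\n/\n^2)^{\otimes l}\longrightarrow G_{k,l}^p.$$
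This map commutes with the operators $a_{(0)}\in\mathfrak L$ and raises weights by $i+j+d_w$. So its kernel is $\mathfrak L$-stable.

Finitely many of these maps are jointly surjective. Hence $G^p|_U$ has a finite $\mathfrak L$-stable filtration in which each quotient is a subquotient in $\mathcal T$ of some $\Omega^{\otimes k}\otimes\mathcal E^{\otimes l}$, with weights raised by $i+j+d_w$, where \eqref{count1} and \eqref{count2} hold. By Lemma \ref{tensor}, the value of $\mu$ on such a quotient is at most
$$k+cl+i+j+d_w\le2i+2j+p_w/2+cl_0=p/2+cl_0.$$
By \eqref{mu}, the assertion holds with $C=cl_0$.
\end{proof}

\section{Extension of the symplectic form}\label{sec-global}

The rest of the proof is geometric. The next lemma is a variant of the extension theorems of van Straten--Steenbrink \cite{SvS} and Flenner \cite{Fl88}, and we follow their method.

\begin{lemma}\label{extension}
Let $Z$ be a normal variety of dimension $m$. Let $\varpi:Z'\to Z$ be a resolution which is an isomorphism over the smooth locus and whose exceptional set $F$ is a simple normal crossing divisor. Let $\theta$ be a rational $1$-form on $Z'$ which is regular outside $\varpi^{-1}(W)$, where $W\subset Z$ is closed of codimension at least $3$. Then $\theta$ is regular on $Z'$.
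\end{lemma}
\begin{proof}
Put $\mathcal G=\Omega^1_{Z'}(\log F)$. Suppose that $\theta$ is not a section of $\mathcal G$, and let $\eta$ be a generic point of the image in $Z$ of its polar locus as a rational section of $\mathcal G$. Then $\eta$ has codimension $c\ge3$. After base change to $\Spec\OO_{Z,\eta}$, the form $\theta$ is a section of $\mathcal G$ outside the closed fibre. The obstruction to extending it lies in $H^1_{\varpi^{-1}(\eta)}(\mathcal G)$.

By Grothendieck duality (see \cite[p.~188]{Lip}), this group is Matlis dual to the stalk at $\eta$ of
$$R^{c-1}\varpi_*(\mathcal G^\vee\otimes\Omega^m_{Z'})=R^{c-1}\varpi_*\big(\Omega_{Z'}^{m-1}(\log F)(-F)\big).$$
Steenbrink's theorem \cite[Theorem 2]{St} states that $R^j\varpi_*(\Omega^i_{Z'}(\log F)(-F))=0$ for $i+j>m$. Since $c\ge3$, the obstruction vanishes, contrary to the choice of $\eta$.

So $\theta$ has at most logarithmic poles along $F$. Finally, \cite[Theorem 3.1]{GK} states that $H^0(Z',\Omega^1_{Z'}(\log F))=H^0(Z',\Omega^1_{Z'})$ for a reduced exceptional divisor $F$ on a log resolution of a normal variety.
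\end{proof}

A leaf of a non-normal Poisson variety need not be the image of a leaf of its normalization. We therefore need one more lemma. It uses the following result of Kaledin \cite[Theorems 2.3 and 2.5]{Ka}: a variety with symplectic singularities has finitely many leaves, and the normalization of the closure of each leaf has symplectic singularities.

\begin{lemma}\label{descent}
Let $Y$ be an irreducible affine Poisson variety whose normalization has symplectic singularities, with form inverse to the bracket. Then every irreducible closed Poisson subvariety $W\subset Y$ is generically symplectic, and its symplectic form $\sigma_W$ is regular on any resolution of $W$.
\end{lemma}
\begin{proof}
Let $\nu:\widetilde Y\to Y$ be the normalization, and let $Z$ be an irreducible component of $\nu^{-1}(W)$ which dominates $W$. The vector fields $\xi_g$ with $g\in\C[Y]$ are tangent to $Z$. Let $S$ be the leaf of $\widetilde Y$ containing the generic point of $Z$, and $\sigma_S$ its symplectic form.

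At a general point $z\in Z$ the map $Z\to W$ is \'etale. So the linear forms $dg=\pm\sigma_S(\xi_g,\cdot)$, $g\in\C[Y]$, span the dual of $T_zZ$. It follows that the vectors $\xi_g$ span $T_zZ$. Hence $W$ is generically symplectic. Evaluating on pairs $\xi_g,\xi_{g'}$ shows that $\nu^*\sigma_W=\sigma_S|_Z$.

Let $W'$ be a resolution of $W$, and let $S'$ be a resolution of $\overline S$ which is an isomorphism over $S$. Choose a resolution $Z'$ of $Z$ which maps to both. By Kaledin's theorem $\sigma_S$ is regular on $S'$. So the pull-back of $\sigma_W$ to $Z'$ is regular. The map $Z'\to W'$ is proper, surjective and generically finite, and taking the trace shows that $\sigma_W$ is regular on $W'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). Each component $Y$ is the closure of a leaf, and $\dim Y_{\le2s}\le2s$ for all $s$. This gives (2).

Assume (2). Since $\omega_{(0)}=\partial$, the function $\bar\omega$ is Poisson central. Each component of $X_V$ is generically symplectic, so $\bar\omega$ is constant on it. As $E\bar\omega=2\bar\omega$, the constant is zero. Hence $\bar\omega$ is nilpotent, as in \cite{AK}.

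Let $\widetilde Y$ be the normalization of a component $Y$ of dimension $2r$. The set $Y\setminus Y_{\le2r-2}$ is smooth and symplectic, and its complement has codimension at least two. So its form extends to a symplectic form $\sigma_Y$ on the smooth locus of $\widetilde Y$. The $1$-form $\theta=\iota_E\sigma_Y$ extends as well. By \eqref{liouville} and Cartan's formula,
$$\sigma_Y=d\theta.$$

By Theorem \ref{local}, $\widetilde Y$ has quotient singularities outside the preimage of $Y_{\le2r-4}$. Quotient singularities are klt, and on a klt variety every differential form on the smooth locus extends to a resolution \cite[Theorem 1.4]{GKKP}. Since $Y_{\le2r-4}$ has codimension at least three, Lemma \ref{extension} shows that $\theta$ is regular on a resolution of $\widetilde Y$. Then so is $d\theta$. This proves (3).

Assume (3). Each irreducible component of $(X_V)_{\le2s}$ is a Poisson subvariety of a component of $X_V$. By Lemma \ref{descent} it is generically symplectic, so its dimension is at most $2s$. This gives (1).

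Finally, let $S$ be a leaf. Its boundary is a finite union of leaves, so it has codimension at least two in $\overline S$. The form of $S$ thus extends to a symplectic form on the smooth locus of the normalization of $\overline S$. It is regular on a resolution by Lemma \ref{descent}.
\end{proof}

\section{Positively graded vertex algebras}

We now combine Theorem \ref{main} with known results on symplectic singularities.

\begin{cor}\label{conical}
Let $V$ be a quasi-lisse conformal vertex superalgebra such that, for some $m\ge1$, the $L(0)$-grading has the form $V=\bigoplus_{d\in\frac1m\Z_{\ge0}}V_d$ with $V_0=\C\vac$. Let $S\subset X_V$ be a leaf of dimension $2r$, and $Z$ the normalization of $\overline S$. Then:
\begin{itemize}
\item[(1)] $Z$ is Gorenstein with rational singularities. The Hilbert series of $\C[Z]$ for the $L(0)$-grading satisfies $H(q^{-1})=q^rH(q)$.
\item[(2)] The group $\pi_1(S)$ is finite.
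\item[(3)] If $r=1$, then $Z\cong\C^2/\Gamma$ for a finite subgroup $\Gamma\subset SL_2(\C)$.
\item[(4)] As $V$ and $S$ vary, the varieties $Z$ form countably many isomorphism classes.
\end{itemize}
\end{cor}
\begin{proof}
The $\C^*$-action given by $L(0)$ permutes the finitely many leaves, so it preserves $S$. Thus $\C[Z]$ is positively graded. By Theorem \ref{main}, $Z$ has symplectic singularities, and its form $\sigma_Z$ has degree $1$.

Symplectic singularities are rational and Gorenstein \cite[Proposition 1.3]{Be}. The canonical module is generated by $\sigma_Z^r$, which has degree $r$. Its Hilbert series is $H(q^{-1})$ by graded local duality. This gives (1), and also (3), since rational Gorenstein surface singularities are Kleinian.

The cone $Z$ is klt. By Braun's theorem \cite{Br}, the smooth locus of a small neighbourhood of a klt point has finite fundamental group. By the contracting action, the same holds for the smooth locus of $Z$. It contains $S$ with complement of codimension at least two, which gives (2).

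Namikawa \cite{Na} proved that there are only finitely many conical symplectic varieties of given dimension and given maximal degree of generators. This gives (4).
\end{proof}

\begin{remark}
(a) Normalization cannot be omitted, even for simple $V$. By \cite{A15}, the associated variety of the admissible affine vertex algebra $L_{-3/2}(G_2)$ is the closure of the $8$-dimensional nilpotent orbit. This closure is not normal \cite{LS}.

(b) Vertex algebras whose associated varieties should be the Kleinian singularities of type $E$ were recently proposed in \cite{WYY}. Part (3) shows that, up to normalization, there is nothing beyond the ADE list in dimension two.

(c) The algebras $\mathcal C_p$, $p\ge2$, of \cite{AdM} are strongly finitely generated and graded as in Corollary \ref{conical}. For every $p$, the conjecture of Adamovi\'c and Milas is therefore equivalent to condition (2) of Theorem \ref{main}, and it implies all the conclusions of the corollary.
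\end{remark}

\section{Future work}

We close with three questions.

\begin{enumerate}
\item Let $V$ be positively graded with $V_0=\C\vac$ and $R_V$ finitely generated. Does nilpotency of $\bar\omega$ alone imply that $V$ is quasi-lisse? By Theorem \ref{main}, this is a question about $X_V$ in codimension at most two. Some hypothesis on the grading is needed, as a commutative algebra with $\partial=0$ and $\omega=0$ shows.

\item Which conical symplectic singularities arise from quasi-lisse vertex algebras? It would also be useful to have a condition on $V$ under which $X_V$ is already normal.

\item Theorem \ref{local} attaches an ADE Dynkin diagram to each branch of a component of $X_V$ along a leaf of codimension two. It would be interesting to recover these diagrams, and the finite groups $\pi_1(S)$, from the representation theory of $V$.
\end{enumerate}

\begin{thebibliography}{GKKP}

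\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai, K. Sun, Classification of quasi-lisse simple affine vertex algebras, arXiv:2611.12723.

\bibitem[AdM]{AdM} D. Adamovi\'c, A. Milas, Vertex algebras related to regular representations of $SL_2$, arXiv:2502.01766.

\bibitem[A1]{A12} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, Math. Z. 270 (2012).

\bibitem[A2]{A15} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015).

\bibitem[ArDS]{ArDS} T. Arakawa, X. Dai, B. Song, Faithful localization of vertex algebra modules, arXiv:2610.34953.

\bibitem[AvEL]{AvEL} T. Arakawa, J. van Ekeren, H. Li, Modular invariance of characters of quasi-lisse vertex algebras, arXiv:2605.29921.

\bibitem[AFM]{AFM} T. Arakawa, A. E. V. Ferrari, S. M\"oller, Vertex superalgebras for hypertoric varieties and 3d abelian gauge theories, arXiv:2606.24708.

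\bibitem[AK]{AK} T. Arakawa, K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, in: Lie Groups, Geometry, and Representation Theory, Birkh\"auser, 2018, 41--57.

\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, F. Malikov, Localization of affine $W$-algebras, Comm. Math. Phys. 335 (2015).

\bibitem[Be]{Be} A. Beauville, Symplectic singularities, Invent. Math. 139 (2000).

\bibitem[BR]{BR} C. Beem, L. Rastelli, Vertex operator algebras, Higgs branches, and modular differential equations, J. High Energy Phys. 08 (2018), 114.

\bibitem[Br]{Br} L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, Invent. Math. 226 (2021).

\bibitem[De]{De} P. Deligne, Cat\'egories tannakiennes, in: The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[F1]{Fl81} H. Flenner, Rationale quasihomogene Singularit\"aten, Arch. Math. 36 (1981).

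\bibitem[F2]{Fl88} H. Flenner, Extendability of differential forms on non-isolated singularities, Invent. Math. 94 (1988).

\bibitem[GK]{GK} P. Graf, S. Kov\'acs, An optimal extension theorem for $1$-forms and the Lipman--Zariski conjecture, Doc. Math. 19 (2014); arXiv:1301.7315.

\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, Differential forms on log canonical spaces, Publ. Math. IH\'ES 114 (2011).

\bibitem[Ka]{Ka} D. Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).

\bibitem[LS]{LS} T. Levasseur, S. P. Smith, Primitive ideals and nilpotent orbits in type $G_2$, J. Algebra 114 (1988).

\bibitem[Li]{Li} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259 (2005).

\bibitem[Lip]{Lip} J. Lipman, Desingularization of two-dimensional schemes, Ann. of Math. 107 (1978).

\bibitem[Na]{Na} Y. Namikawa, A finiteness theorem on symplectic singularities, Compos. Math. 152 (2016).

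\bibitem[Pa]{Pa} D. Panyushev, Rationality of singularities and the Gorenstein property for nilpotent orbits, Funct. Anal. Appl. 25 (1991).

\bibitem[Se]{Se} A. Seidenberg, Differential ideals in rings of finitely generated type, Amer. J. Math. 89 (1967).

\bibitem[St]{St} J. Steenbrink, Vanishing theorems on singular spaces, Ast\'erisque 130 (1985).

\bibitem[vSS]{SvS} D. van Straten, J. Steenbrink, Extendability of holomorphic differential forms near isolated hypersurface singularities, Abh. Math. Sem. Univ. Hamburg 55 (1985).

\bibitem[WYY]{WYY} Y.-N. Wang, W. Yan, P. Yang, Higgs branch and VOA of 4d $\mathcal N=2$ SCFTs from IIB, arXiv:2603.01742.

\bibitem[Wa]{Wa} K.-i. Watanabe, Rational singularities with $k^*$-action, in: Commutative Algebra (Trento, 1981), Dekker, 1983.

\bibitem[We]{We} A. Weinstein, The local structure of Poisson manifolds, J. Differential Geom. 18 (1983).

\bibitem[Zh]{Zh} Y. Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. 9 (1996).

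\end{thebibliography}

\end{document}
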